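\documentclass[11pt]{amsart}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage{hyperref}

\newcommand\statement[2]{\par\medskip\noindent\textbf{#1.} {\itshape #2}\par\medskip}
\newcommand\bC{\mathbb C}
\newcommand\bF{\mathbb F}
\newcommand\bH{\mathbb H}
\newcommand\bP{\mathbb P}
\newcommand\bQ{\mathbb Q}
\newcommand\bR{\mathbb R}
\newcommand\bZ{\mathbb Z}
\newcommand\cF{\mathcal F}
\newcommand\cI{\mathcal I}
\newcommand\cO{\mathcal O}
\newcommand\cW{\mathcal W}
\newcommand\bmu{\boldsymbol{\mu}}
\newcommand\rH{\mathrm H}
\DeclareMathOperator\Gal{Gal}
\DeclareMathOperator\GL{GL}
\DeclareMathOperator\SL{SL}
\DeclareMathOperator\Sp{Sp}
\DeclareMathOperator\SO{SO}
\DeclareMathOperator\Nrd{Nrd}
\DeclareMathOperator\Ind{Ind}
\DeclareMathOperator\rk{rk}

\title{Galois action on anomalies and Noether's problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

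\begin{document}

\begin{abstract}
We show that Noether's problem over $\bQ$ has a negative answer for the generalized quaternion group of order $2^n$ for every $n\geq 4$. The case $n=4$ is a theorem of Serre. More precisely, over a subfield $k\subset\bR$ the field of invariants is rational if $\cos(\pi/2^{n-2})\in k$, and is not even retract rational otherwise. The same obstruction rules out generic polynomials over $\bQ$ for all groups with such a Sylow subgroup, and for $\Sp_{2m}(\bF_q)$ whenever $q\equiv\pm1 \bmod 8$. It also gives a group of order $64$ for which Noether's problem has a positive answer over $\bC$ and a negative answer over $\bR$. The obstruction is an anomaly which is Galois-invariant, but is not the anomaly of any representation defined over the ground field.
\end{abstract}

\maketitle

Noether's problem asks whether the field $k(G)=k(x_g : g\in G)^G$ of invariant rational functions on the regular representation of a finite group $G$ is purely transcendental over $k$. Over $\bQ$, the answer is yes for the quaternion group $Q_8$ \cite{Grobner}. Serre showed that it is no for $Q_{16}$, and for every group with Sylow $2$-subgroup $Q_{16}$ \cite[Theorem 34.7]{GMS}. For the larger generalized quaternion groups there are positive results over fields containing enough roots of unity \cite{Kang}, but to our knowledge the problem over $\bQ$ has remained open for every order $2^n\geq32$. Our Main Theorem, in \S\ref{sec:main}, settles it for all $n$ and over every subfield of $\bR$. It also treats the groups $\Sp_{2m}(\bF_q)$, and it gives a group for which the answers over $\bR$ and over $\bC$ differ. We know of no earlier example of the latter.

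The idea comes from Johnson-Freyd's study of gauge anomalies of vertex operator algebras \cite{JF}. A Galois automorphism which raises roots of unity to the $u$th power also relabels the twisted sectors, and as a result multiplies anomalies by $u^2$. Only anomalies of order dividing $24$ can therefore be defined over $\bQ$. We will see that for $Q_{2^n}$, $n\geq4$, the $2$-part of this bound is attained by a quaternionic representation and by no rational one, and that the discrepancy obstructs rationality. Section~\ref{sec:warmup} is a warm-up in cohomological degree two. Section~\ref{sec:criterion} proves a criterion in degree three, valid for any finite group, and \S\ref{sec:questions} collects open questions. No result about vertex algebras is used in the proofs.

\section{Noether's problem in degree two}\label{sec:warmup}

This section recalls known material, arranged so as to match the argument that follows. General references are \cite{GMS,JLY}. All fields have characteristic zero.

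\subsection{Three kinds of rationality}\label{rationality}
A finitely generated extension $K/k$ is \emph{rational} if it is purely transcendental, and \emph{stably rational} if some $K(t_1,\dots,t_r)$ is rational. It is \emph{retract rational} if it is the function field of a variety which is a retract of an open subset of affine space. Each condition implies the next. Retract rationality is preserved by extending $k$, and $K$ is retract rational if and only if $K(t)$ is \cite{Saltman84}.

If $V$ is a faithful representation of $G$ over $k$ and $V'$ is any representation, then $k(V\oplus V')^G$ is purely transcendental over $k(V)^G$. This is the \emph{no-name lemma}. It shows that retract rationality of $k(G)$ can be tested on $k(V)^G$ for any faithful $V$. By theorems of Saltman and DeMeyer, $k(G)$ is retract rational if and only if $G$ has a generic polynomial over $k$ \cite[Chapter 5]{JLY}.

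\subsection{Unramified classes}\label{unramified}
Write $\rH^i(K)$ for Galois cohomology with coefficients in $\bZ/2$, and $(f)\in \rH^1(K)$ for the class of $f\in K^\times$. A discrete valuation $v$ of $K$, trivial on $k$ and with residue field $\kappa$, has a residue map $\partial_v:\rH^i(K)\to \rH^{i-1}(\kappa)$. It satisfies
\begin{equation}\label{eqn-residue}
 \partial_v\bigl(y\cup(f)\bigr)=v(f)\,y_\kappa \qquad\text{for } y\in \rH^{i-1}(k).
\end{equation}
A class is \emph{unramified} if all its residues vanish. If $K/k$ is retract rational, then every unramified class comes from $\rH^i(k)$ \cite[Proposition 2.15]{Merkurjev08}.

\subsection{Galois action on twisted sectors}\label{sectors}
Let $L/K$ be Galois with group $G$, and let $v$ be as above. Choose an extension of $v$ to $L$, with residue field $\lambda$, uniformizer $\pi$, decomposition group $D$ and inertia group $I$. Then $I$ is cyclic, say generated by $g$ of order $e$, and we say that $v$ lies in the \emph{$g$-twisted sector}. The map $h\mapsto h(\pi)/\pi \bmod \pi$ is an isomorphism $I\to\bmu_e(\lambda)$. It intertwines conjugation by $D$ with the action of $D/I=\Gal(\lambda/\kappa)$. So an element of $\Gal(\lambda/\kappa)$ which raises the $e$th roots of unity to the $u$th power lifts to an element of $G$ conjugating $g$ to $g^u$. This is the local form of Fried's branch cycle lemma, and it corresponds to the relabelling of twisted modules in \cite[\S3.4]{JF}.

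Call $g\in G$ \emph{visible} if its order is not divisible by $4$, or if it is conjugate to $g^u$ for some $u\equiv 3 \bmod 4$. Applying the previous paragraph to an automorphism that moves $\sqrt{-1}$ gives:

\statement{Lemma}{If $v$ lies in the $g$-twisted sector and $\sqrt{-1}\notin\kappa$, then $g$ is visible.\qed}

\subsection{The cyclic group of order eight}
Let $G=\bZ/8$ and $K=\bQ(G)$, and let $K(\sqrt f)$ be the quadratic subextension of $\bQ(x_g)/K$. The class $(2)\cup(f)$ is unramified. Indeed, if $v(f)$ is odd then the inertia group is all of $G$, so $\kappa$ contains $\bmu_8$ by \S\ref{sectors}, and $2$ is a square in $\kappa$. The class is not constant, because it vanishes on the split extension and not on the unramified extension of $\bQ_2$ of degree $8$. This is Wang's counterexample to Grunwald's theorem, which Saltman used to show that $\bZ/8$ has no generic polynomial over $\bQ$ \cite{Saltman82}.

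The argument has two halves: a calculation in each twisted sector, and a reason why the class is nonzero. Since it starts from a character of order $8$, it says nothing about quaternion groups, whose abelianization is $(\bZ/2)^2$. We will carry out both halves one degree higher.

\section{Anomalies of quaternionic representations}\label{sec:criterion}

From now on $k$ is a subfield of $\bR$ and $G$ is a finite group. We write $R_k(G)$ for the ring of virtual representations over $k$.

\subsection{Quaternionic representations}
Let $\bH_k$ be Hamilton's quaternion algebra $(-1,-1)$ over $k$, and put $\bH_A=\bH_k\otimes_kA$. A \emph{quaternionic representation over $k$} is a right $\bH_k$-module $W=\bH_k^m$ together with a homomorphism $\rho:G\to\GL_m(\bH_k)$. We write $\rk W=m$, and
$$ a_W(g)=\rk W-\rk W^g. $$
The isomorphism $\bH_\bC\cong\mathrm{Mat}_2(\bC)$ turns $W$ into a complex representation $W_\bC$ of dimension $2m$, with $W\otimes_k\bC\cong W_\bC^{\oplus2}$. Since $k\subset\bR$, the representation $W_\bC$ is symplectic. In particular the reduced norm $\Nrd\rho(g)=\det(g|W_\bC)$ equals $1$. The \emph{anomaly} of $W$ is
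$$ c_2(W_\bC)\in \rH^4(G;\bZ)\cong \rH^3(G;\bmu), $$
where $\bmu\subset\bC^\times$ is the group of roots of unity.

\subsection{Physical interpretation}
Up to sign, $c_2(W_\bC)$ is the gauge anomaly of a system of chiral fermions valued in $W_\bC$. The number $a_W(g)$ is the sum of the twist angles in the $g$-twisted sector, each taken in $[0,1)$. For such free theories, the law $\alpha\mapsto u^2\alpha$ of \cite{JF} is the Galois action on second Chern classes, which goes back to Grothendieck \cite{Grothendieck}; see also \cite{EM}.

The character of $W_\bC$ takes values in $k$, so its anomaly is Galois-invariant. One may still ask whether it is the anomaly of a theory that is itself defined over $k$, meaning of a class in $R_k(G)$. We will see that a negative answer produces a nonzero class in $\rH^3(k(G))$, whose residues are given by the numbers $a_W(g)$.

\subsection{Construction of the invariant}\label{construction}
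Let $V$ be the sum of three copies of the regular representation of $G$ over $k$, and put $L=k(V)$ and $K=L^G$. These fields are formally real, so $\bH_K$ and $\bH_L$ are division algebras. Let $G$ act diagonally on $W\otimes_kL$, and set $M=(W\otimes_kL)^G$. Galois descent gives $M\otimes_KL=W\otimes_kL$, so $M$ is a free $\bH_K$-module of rank $m$. A basis of $M$ forms the columns of a matrix $B\in\GL_m(\bH_L)$ with $\rho(g)\cdot{}^gB=B$ for all $g$. Since $\Nrd\rho(g)=1$, the element $x=\Nrd B$ lies in $K^\times$. Define
$$ \varepsilon(W)=(-1)\cup(-1)\cup(x)\in \rH^3(K). $$

We use two standard facts. Over any field $F$, the reduced norms of $\GL_m(\bH_F)$ are the reduced norms of $\bH_F^\times$. And $(-1)\cup(-1)\cup(f)$ vanishes if and only if $f$ is such a reduced norm \cite[Theorem 12.2]{MS}. It follows that $\varepsilon(W)$ does not depend on the basis, and that it vanishes over $L$.

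The class $\varepsilon(W)$ is the Rost invariant of $\SL_m(\bH)$, evaluated on the generic $G$-torsor. Unramified invariants of quadratic forms are Serre's tool for $Q_{16}$ \cite[\S\S33--34]{GMS}, and Merkurjev used the Rost invariant to find non-rational classifying varieties of connected groups \cite{Merkurjev02}.

\subsection{Residues}\label{residues}

\statement{Proposition}{If $a_W(g)$ is even for every visible $g\in G$, then $\varepsilon(W)$ is unramified.}

\begin{proof}
Let $v$ be a discrete valuation of $K$, trivial on $k$, and keep the notation of \S\ref{sectors}. By (\ref{eqn-residue}), the residue of $\varepsilon(W)$ is $v(x)$ times the Brauer class of $\bH_\kappa$. We may therefore assume that $\bH_\kappa$ is a division algebra. Then $\sqrt{-1}\notin\kappa$, so the inertia generator $g$ is visible. It suffices to show that $v(x)\equiv a_W(g)\bmod 2$.

Let $\hat K\subset\hat L$ be the completions, with valuation rings $\cO\subset\cO'$, so that $D=\Gal(\hat L/\hat K)$. As $\bH_\kappa$ is a division algebra, every nonzero element of $\bH_{\hat K}$ is a unit of $\bH_\cO$ times a power of a uniformizer of $\hat K$. This has two consequences: reduced norms from $\bH_{\hat K}^\times$ have even valuation, and finitely generated torsion-free $\bH_\cO$-modules are free. Choose an $\bH_\cO$-basis of the lattice
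$$ \Lambda=(W\otimes_k\cO')^D\ \subset\ (W\otimes_k\hat L)^D=M\otimes_K\hat K, $$
and let $B'\in\GL_m(\bH_{\hat L})$ be the corresponding matrix. Then $B'\in B\cdot\GL_m(\bH_{\hat K})$, so $v(x)\equiv v(\Nrd B')\bmod2$.

As an $\hat L$-linear endomorphism of $W\otimes_k\hat L$, the matrix $B'$ has determinant $(\Nrd B')^2$. Since $\hat L/\hat K$ has ramification index $e$,
\begin{equation}\label{eqn-length}
 2e\,v(\Nrd B')=\operatorname{length}_{\cO'}\bigl((W\otimes_k\cO')/\cO'\Lambda\bigr).
\end{equation}
The ring $\cO''=(\cO')^I$ is unramified over $\cO$, so $\Lambda\otimes_\cO\cO''=(W\otimes_k\cO')^I$ by Galois descent. It contains a primitive $e$th root of unity $\zeta$, and we may choose $\zeta$ and $\pi$ so that $g(\pi)=\zeta\pi$. Write $W\otimes_k\cO''=\bigoplus_{0\leq r<e}W_r$, where $g$ acts on $W_r$ by $\zeta^{-r}$. Then $(W\otimes_k\cO')^I=\bigoplus_r\pi^rW_r$. The length in (\ref{eqn-length}) is thus $\sum_r r\,n_r$, where $n_r$ is the $\cO''$-rank of $W_r$. Because $k$ is real, $n_r=n_{e-r}$ for $0<r<e$. Also $\sum_{r>0}n_r=4a_W(g)$. The length is therefore $2e\,a_W(g)$, and $v(\Nrd B')=a_W(g)$.
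\end{proof}

\subsection{Descent of the anomaly}\label{descent}
The next statement is a version over $k$ of the known relation between generically trivial classes of degree three and Chern classes; compare \cite{EKLV} and, for finite groups over $\bC$, \cite{Peyre}. We give a direct proof.

\statement{Proposition}{If $\varepsilon(W)=0$, then $c_2(W_\bC)=c_2(U\otimes_k\bC)$ for some $U\in R_k(G)$.}

\begin{proof}
Let $V^\circ\subset V$ be the open set on which $G$ acts freely, and let $X=V^\circ/G$. This is a smooth quasi-projective variety with function field $K$. The complement of $V^\circ$ is a union of linear subspaces of codimension at least $3$, so $V^\circ(\bC)$ is $4$-connected and
$$ \rH^4(X(\bC);\bZ)=\rH^4(G;\bZ). $$
Under this identification, the Chern class of a representation is the Chern class of the associated bundle on $X(\bC)$.

The representation $W$ descends to a vector bundle $\cW$ on $X$ with a right action of $\bH_k$, whose generic fibre is $M$. By hypothesis $x$ is a reduced norm. After rescaling one basis vector of $M$ by a quaternion, we may assume that $\Nrd B=1$. Let $\cW'\subset M$ be the free $\bH_k\otimes\cO_X$-module spanned by this basis, and put $\cI=\cW\cap\cW'$.

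After pullback along the \'etale map $V^\circ\to X$, the lattices $\cW$ and $\cW'$ differ by the linear map $B$, whose determinant is $1$. So at the generic point of any prime divisor of $X$, the torsion sheaves $\cW/\cI$ and $\cW'/\cI$ have the same length. The quaternion algebra over the residue field at that point has only one simple module, so the two sheaves also have the same composition factors there as $\bH_k\otimes\cO_X$-modules. The localization sequence for Grothendieck groups now gives an equation
\begin{equation}\label{eqn-G0}
 [\cW]-[\cW']=[\cW/\cI]-[\cW'/\cI]=\sum_i\pm[\cF_i]
\end{equation}
in the Grothendieck group of coherent $\bH_k\otimes\cO_X$-modules, with each $\cF_i$ supported in codimension at least $2$.

Let $\Phi$ be the exact functor to coherent sheaves on $X_\bC$ which extends scalars to $\bC$ and then takes the image of a rank-one idempotent in $\bH_\bC$. Then $\Phi(\cF)^{\oplus2}\cong\cF\otimes_k\bC$. The bundle $\Phi(\cW')$ is trivial, and $\Phi(\cW)$ is the bundle associated to $W_\bC$.

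Recall that a sheaf supported in codimension at least $2$ on a smooth variety has $c_1=0$, and that its $c_2$ is minus the class of its codimension-$2$ cycle \cite[Example 15.3.1]{Fulton}. Let $Z\subset X$ be a subvariety of codimension $2$. The $\cO_X$-length of $\cF_i$ at the generic point of $Z$ is even, because a simple $\bH_{k(Z)}$-module has dimension $2$ or $4$ over $k(Z)$. Call this length $2\ell_{i,Z}$. The codimension-$2$ cycle of $\Phi(\cF_i)$ is then $\sum_Z\ell_{i,Z}[Z_\bC]$. Applying $\Phi$ and $c_2$ to (\ref{eqn-G0}), we find
$$ c_2(W_\bC)=c_2(\xi\otimes_k\bC),\qquad\text{where}\quad \xi=\sum_{i,Z}\pm\ell_{i,Z}[\cO_Z]\in \mathrm K_0(X). $$
Finally, $R_k(G)=\mathrm K_0^G(V)\to \mathrm K_0^G(V^\circ)=\mathrm K_0(X)$ is surjective, by homotopy invariance and localization in equivariant K-theory \cite{Thomason}. Take for $U$ any preimage of $\xi$.
\end{proof}

\subsection{A criterion}\label{criterion}

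\statement{Theorem}{Let $W$ be a quaternionic representation of $G$ over $k\subset\bR$. Suppose that
\begin{enumerate}
\item[(a)] $a_W(g)$ is even for every visible $g\in G$;
\item[(b)] $c_2(W_\bC)\neq c_2(U\otimes_k\bC)$ for every $U\in R_k(G)$.
\end{enumerate}
Then $k(G)$ is not retract rational over $k$.}

\begin{proof}
By \S\ref{residues} and \S\ref{descent}, the class $\varepsilon(W)\in\rH^3(K)$ is unramified and nonzero. It vanishes over $L$, and $\rH^3(k)\to \rH^3(L)$ is injective because $L/k$ is rational. So $\varepsilon(W)$ does not come from $\rH^3(k)$. Now apply \S\ref{unramified} and \S\ref{rationality}.
\end{proof}

\section{Main result}\label{sec:main}

For $n\geq3$, put $N=2^{n-1}$ and $\eta=2\cos(2\pi/N)$. The generalized quaternion group of order $2^n$ is
$$ Q=Q_{2^n}=\langle c,j \mid c^N=1,\ j^2=c^{N/2},\ jcj^{-1}=c^{-1}\rangle. $$

\statement{Main Theorem}{Let $k$ be a subfield of $\bR$.
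\begin{enumerate}
\item If $\eta\in k$, then $k(Q_{2^n})$ is rational over $k$.
\item Suppose that $\eta\notin k$. Let $G$ be a finite group with Sylow $2$-subgroup $Q_{2^n}$, or let $G=\Sp_{2m}(\bF_q)$, where $m\geq1$ and $2^n$ is the exact power of $2$ dividing $q^2-1$. Then $k(G)$ is not retract rational over $k$.
\item Let $G=Q_{16}\rtimes\langle s\rangle$, where $s$ has order $4$, $scs^{-1}=c^5$ and $sjs^{-1}=j$. Then $\bC(G)$ is rational over $\bC$, but $\bR(G)$ is not retract rational over $\bR$.
\end{enumerate}}

Since $\eta$ is irrational for $n\geq4$, part (2) has the following consequence.

\statement{Corollary}{Noether's problem over $\bQ$ has a negative answer, and there is no generic polynomial over $\bQ$, for $Q_{2^n}$ whenever $n\geq4$, and for $\SL_2(\bF_q)$ and $\Sp_{2m}(\bF_q)$ whenever $q\equiv\pm1\bmod 8$.}

Serre's theorem covers $Q_{16}$, and hence $\SL_2(\bF_q)$ for $q\equiv\pm7\bmod16$. Part (1) is elementary and is included to show that part (2) is sharp; for $n=3$ and $n=4$ it is contained in \cite{Grobner} and \cite{CHK}.

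\subsection{Recollection on quaternion groups}\label{recollection}
Let $C=\langle c\rangle$, and let $\chi$ be the character $c\mapsto \exp(2\pi i/N)$. Then $\rH^4(C;\bZ)$ is cyclic of order $N$, generated by $y^2$, where $y=c_1(\chi)$. The element $z=c^{N/2}$ is central, and is the only involution in $Q$. For odd $r$, the only irreducible complex representation of $Q$ whose restriction to $C$ contains $\chi^r$ is $\Ind_C^Q\chi^r$. It contains $\chi^r$ once and is symplectic, so it occurs with even multiplicity in every real representation.

The group $\Gal(\bQ(\eta)/\bQ)=(\bZ/N)^\times/\pm1$ is cyclic of order $N/4$. The field $\bQ(\eta)$ contains $\sin(2\pi/N)$, so $Q$ embeds in $\bH_{k(\eta)}^\times$ by $c\mapsto\cos(2\pi/N)+i\sin(2\pi/N)$ and $j\mapsto j$. Left multiplication makes
$$ W_0=\bH_{k(\eta)} $$
a quaternionic representation of $Q$ over $k$, of rank $[k(\eta):k]$. No element other than $1$ fixes a nonzero vector of $W_0$.

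The relation to the number $24$ is as follows. The group $\rH^4(Q;\bZ)$ is cyclic of order $2^n$, generated by $\omega=c_2(\Ind_C^Q\chi)$. When $k=\bQ$, the representation $(W_0)_\bC$ is the sum of the $2^{n-3}$ Galois conjugates of $\Ind_C^Q\chi$, whose anomalies are the classes $u^2\omega$. Their sum is an odd multiple of $2^{n-3}\omega$, and so generates the $24$-torsion subgroup. We now check that rational representations fall short of this by a factor of $2$. It is enough to compute on $C$.

\subsection{Summing over Galois orbits}\label{orbits}
Let $\Gamma\subset(\bZ/N)^\times/\pm1$ be a subgroup of order $d\geq2$. Note that $2d$ divides $N$. Call a virtual representation of $Q$ \emph{$\Gamma$-stable} if its character has the same value at $h$ and $h^u$, for all $h\in C$ and $u\in\Gamma$.

\statement{Lemma}{If $U$ is a $\Gamma$-stable virtual real representation of $Q$, and $W$ is a quaternionic representation with $W_\bC$ $\Gamma$-stable, then in $\rH^4(C;\bZ)$ we have
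$$ c_2(U\otimes\bC)\equiv0 \qquad\text{and}\qquad c_2(W_\bC)\equiv a_W(z)\,y^2 \pmod{2d}. $$}

\begin{proof}
In either case the restriction to $C$ has the form
$$ m_0+m_{N/2}\,\chi^{N/2}+\sum_r m_r(\chi^r+\chi^{-r}), $$
where $r$ runs over $\bZ/N\smallsetminus\{0,N/2\}$ modulo sign. Since $N$ divides $(N/2)^2$, its second Chern class is $-\sum_r m_r\,r^2y^2$. The multiplicities $m_r$ are constant on $\Gamma$-orbits.

Let $u$ be an odd integer representing a generator of $\Gamma$. Let $O$ be the orbit of $r=2^br'$, with $r'$ odd, and write $|O|=2^t$. Then, modulo $N$,
$$ \sum_{\varrho\in O}\varrho^2=r^2\sum_{i=0}^{2^t-1}u^{2i}=r^2\prod_{i=1}^{t}\bigl(1+u^{2^i}\bigr). $$
Each factor of the product is $2$ modulo $4$, so the right-hand side is an odd multiple of $4^b|O|$. The stabilizer of $\pm r$ in $(\bZ/N)^\times/\pm1$ consists of the classes congruent to $\pm1$ modulo $N/2^b$, and has order $2^b$. So if $b\geq1$, then $|O|\geq d/2^b$ and the sum is divisible by $2d$. If $b=0$, then $|O|=d$ and the sum is congruent to $|O|$ modulo $2d$. Adding up the orbits, the Chern class is congruent to $\bigl(\sum_{r\text{ odd}}m_r\bigr)y^2$ modulo $2d$.

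For $W$, the sum $\sum_{r\text{ odd}}m_r$ is half the dimension of the $(-1)$-eigenspace of $z$ on $W_\bC$, which is $a_W(z)$. For $U$, each $m_r$ with $r$ odd is even by \S\ref{recollection}. These $r$ fall into orbits of size $d$, so the sum is divisible by $2d$.
\end{proof}

\subsection{Groups containing a wreath product}\label{wreath}
We prove part (2). Put $\Gamma=\Gal(k(\eta)/k)$ and $d=|\Gamma|$. By hypothesis $d$ is a power of $2$ greater than $1$. Real and quaternionic representations over $k$ have $k$-valued characters, so they are $\Gamma$-stable.

For $h$ in the wreath product $Q\wr S_m$, let $t(h)$ be the number of cycles of the underlying permutation whose cycle product in $Q$ is trivial. Identify $Q$ with the first factor of the base group $Q^m$, so that $t(z)=m-1$.

\statement{Claim}{Each group $G$ in part \textup{(2)} has a subgroup $H\cong Q\wr S_m$ of odd index, for some $m\geq1$, such that $t(h)=m-1$ for every $h\in H$ which is conjugate in $G$ to $z$.}

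If $Q$ is a Sylow subgroup, take $m=1$. For $G=\Sp_{2m}(\bF_q)$, recall that the Sylow $2$-subgroup of $\SL_2(\bF_q)$ is $Q$, and take $H=Q\wr S_m\subset\SL_2(\bF_q)\wr S_m\subset G$. The $2$-part of $|G|=q^{m^2}\prod_{i=1}^m(q^{2i}-1)$ is that of $2^{nm}m!$, so the index is odd. A nontrivial element of $Q$ has no eigenvalue $1$ on $\bF_q^2$. So the fixed space of $h\in H$ on $\bF_q^{2m}$ has dimension $2t(h)$, which is invariant under conjugation in $G$. This proves the Claim.

Let $H$ act on $W_1=W_0^{\oplus m}$ in the natural way, so that $\rk W_1^h=d\,t(h)$, and put
$$ W=\Ind_H^G W_1. $$
We verify the two hypotheses of \S\ref{criterion}. For $g\in G$, the module $W^g$ is a direct sum of modules isomorphic to $W_1^h$, for various $h\in H$, with one summand for each orbit of $g$ on $G/H$. So $a_W(g)$ is a multiple of $d$, and (a) holds.

Let $f$ be the number of points of $G/H$ fixed by $z$. Every nontrivial subgroup of $Q$ contains the central element $z$, so $Q$ acts freely on the remaining points. Hence $[G:H]-f$ is divisible by $2^n$, and in particular $f$ is odd. By the Claim, each fixed point contributes $d$ to $a_W(z)$. Each pair of points exchanged by $z$ contributes $md$. Therefore
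$$ a_W(z)=fd+\frac{[G:H]-f}{2}\,md\equiv d\pmod{2d}. $$
By the Lemma in \S\ref{orbits}, the restriction of $c_2(W_\bC)$ to $C$ is nonzero modulo $2d$, while that of $c_2(U\otimes_k\bC)$ is zero modulo $2d$ for every $U\in R_k(G)$. So (b) holds, and part (2) follows.

\subsection{The rational case}
We prove part (1). If $\eta\in k$, then $Q\subset\bH_k^\times$, and $V=\bH_k$ is a faithful irreducible representation of $Q$ over $k$. By the no-name lemma it suffices to show that $k(V)^Q$ is rational. The reduced norm is a $Q$-invariant quadratic function on $V$, so $k(V)^Q=k(\bP V)^{\bar Q}(\Nrd)$, where $\bar Q=Q/\langle z\rangle$. The projective space $\bP V$ contains $\bH^\times/\mathbb G_m=\SO_3$ as an open subset, and $\bar Q$ acts on it by left translation. So we must show that $\bar Q\backslash\SO_3$ is rational.

Here $\SO_3$ acts on the pure quaternions. The stabilizer $\mathrm O_2$ of the line through $i$ contains $\bar Q$, and $\bar Q$ contains the Klein four-group $A$ generated by $i$ and $j$. The quotient $\mathrm O_2\backslash\SO_3$ is the open subset of $\bP^2$ consisting of anisotropic lines. Let $Y$ be the generic fibre of $\bar Q\backslash\SO_3\to \mathrm O_2\backslash\SO_3$. Since $\bar Q$ meets both components of $\mathrm O_2$, the curve $Y$ is geometrically isomorphic to $\bar Q\backslash \mathrm O_2\cong\mathbb G_m$.

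The quotient $A\backslash\SO_3$ parameterizes ordered triples of mutually orthogonal anisotropic lines. The generic line extends to such a triple over $k(\bP^2)$, by diagonalizing the quadratic form on its orthogonal complement. So $Y$ has a point over $k(\bP^2)$. A geometrically integral smooth curve of genus zero with a point is rational, and part (1) follows.

\subsection{Completion of the proof}
It remains to prove part (3). The field $\bR$ has no Galois conjugation that moves $\sqrt2$, and the element $s$ is there to replace it.

Start with the representation $\bH_{\bQ(\sqrt2)}$ of $Q_{16}$ over $\bQ$. The nontrivial automorphism of $\bQ(\sqrt2)$ acts on it $\bH_\bQ$-linearly, sends $c=(1+i)/\sqrt2$ to $-c=c^5$, and fixes $j$. Letting $s$ act by this automorphism and extending scalars, we get a quaternionic representation $W$ of $G$ over $\bR$, of rank $2$ and with kernel $\langle s^2\rangle$.

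An element $g$ that maps to a generator of $G/Q_{16}\cong\bZ/4$ has order divisible by $4$, and can be conjugate to $g^u$ only if $u\equiv1\bmod4$. So it is not visible. Every other element acts on $W$ as an element of $Q_{16}$, so that $a_W(g)\in\{0,2\}$. Thus (a) holds. Since $c$ is conjugate to $c^5$, every representation of $G$ is $\Gamma$-stable for $\Gamma=(\bZ/8)^\times/\pm1$, which has order $d=2$. We have $a_W(z)=2\not\equiv0\bmod4$, so (b) follows from \S\ref{orbits}. Hence $\bR(G)$ is not retract rational.

Over $\bC$, put $\bar G=G/\langle s^2\rangle$, a group of order $32$. The representation $W_\bC$ of $\bar G$ is faithful. It is irreducible, because $s$ exchanges its two inequivalent $Q_{16}$-constituents. Let $\psi$ be a faithful character of $G/Q_{16}$. Then $W_\bC\oplus\psi$ is a faithful summand of the regular representation of $G$, and $\bC(W_\bC\oplus\psi)^G=\bC(W_\bC\oplus\psi^2)^{\bar G}$. By the no-name lemma, $\bC(G)$ and $\bC(\bar G)$ are purely transcendental over $\bC(W_\bC)^{\bar G}$, of degrees $60$ and $28$ respectively. So $\bC(G)$ is isomorphic to a purely transcendental extension of $\bC(\bar G)$. Noether's problem over $\bC$ has a positive answer for every group of order $32$ \cite{CHKP}, so $\bC(G)$ is rational. This proves the Main Theorem. \qed

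\section{Questions and conjectures}\label{sec:questions}

\subsection{Fields that are not real}
The invariant $\varepsilon(W_0)$ can be defined over any field of characteristic zero. It is a transfer from $k(\eta)$ of a multiple of $(-1)\cup(-1)$, so it vanishes when $\bH_{k(\eta)}$ splits. We know of no other obstruction, which suggests:

\statement{Conjecture}{Let $k$ be a field of characteristic zero. Then $k(Q_{2^n})$ is retract rational if and only if $\eta\in k$ or $-1$ is a sum of two squares in $k(\eta)$.}

The Main Theorem proves this for subfields of $\bR$. For $n\geq4$, the Conjecture predicts that $Q_{2^n}$ has a generic polynomial over every completion of $\bQ$, although it has none over $\bQ$ itself.

\subsection{The other $2$-groups of maximal class}
The dihedral and semidihedral groups of order $2^n$ have no irreducible representations of quaternionic type. Every quaternionic representation of one of these groups over $\bQ$ is extended from a representation over $\bQ$ or an imaginary quadratic extension of a real field, and we have not found one that satisfies both hypotheses of \S\ref{criterion}.

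\statement{Question}{Do the dihedral and semidihedral groups of order $2^n$ have generic polynomials over $\bQ$ for all $n$?}

\subsection{Simple groups and vertex algebras}
The groups $\Sp_{2m}(\bF_q)$ in the Corollary are quasisimple, but our representations do not descend to their simple quotients. Over $\bC$, the unramified Brauer group gives no obstruction for any finite simple group \cite{Kunyavskii}, so degree three is the first place to look.

\statement{Question}{Is there a nonabelian finite simple group $G$ for which $\bQ(G)$ has a nonconstant unramified class of degree three?}

We have used only the anomalies of free fermions. By \cite{JF}, and subject to the regularity hypothesis made there, any action of $G$ on a holomorphic vertex operator algebra defined over $\bQ$ has an anomaly of order dividing $24$. Such anomalies need not be Chern classes of complex representations. We expect the residues of the corresponding classes over $\bQ(G)$ to be the Brauer classes of the categories of twisted modules. It would be interesting to find an action for which all of these vanish while the anomaly is not a Chern class.

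\end{document}
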